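\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{introthm}{Theorem}
\newtheorem*{introcor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\title{Convergence of the Marvizi--Melrose series\\
and the spectrum of an ellipse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The perimeter of the longest $q$-gon inscribed in a strictly convex
analytic plane domain has an asymptotic expansion $L+\sum c_kq^{-2k}$,
whose coefficients are determined by the Dirichlet spectrum. We prove, by
a recursion on formal changes of coordinates, that this series converges
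exactly when the billiard is analytically integrable near the boundary.
The one-sided bound $c_k\le C^k$ is already enough.

It follows that every strictly convex analytic domain isospectral to an
ellipse has a collar foliated by caustics. We also prove that every
ellipse, whatever its eccentricity, is determined among nearby analytic
domains by this series, and hence by its spectrum.
\end{abstract}

\section*{Introduction}

By a \textit{table} we mean a bounded plane domain $\Omega$ whose boundary
is a real analytic closed curve of positive curvature. Let $L$ be its
perimeter and $L_q$ the greatest perimeter of an inscribed convex $q$-gon.
Marvizi and Melrose \cite{MM} found an asymptotic expansion
\begin{equation}\label{MM}
L_q\sim L+\sum_{k\ge1}c_k\,q^{-2k}
\end{equation}
and showed that its coefficients can be read from the spectrum of the
Laplacian. Up to normalisation they are the Taylor coefficients at $0$ of
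Mather's $\beta$-function \cite{Sib,Sor}. The series converges for an
ellipse. We study two questions: for which tables does it converge, and
does it recognise an ellipse?

The series is a purely formal invariant, and non-congruent smooth domains
can share it \cite{BK}. For a table, the perimeters of the convex billiard
$q$-gons differ by exponentially small amounts \cite{MRT}, so the break-up
of caustics is invisible at each finite order. We know of no earlier
criterion for convergence. The parallel question for Birkhoff normal forms
is raised in \cite[\S2.1]{EFK} and \cite{Kri}. Krikorian \cite{Kri} showed
that convergence makes the gaps between invariant curves abnormally small.
De la Llave and Saprykina \cite{LS} obtained integrability for a special
class of normal forms of autonomous systems at a torus of zero frequency.

On the second question, Hezari and Zelditch \cite{HZ} proved that ellipses
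of small eccentricity are determined by their spectrum, and Koval
\cite{Kov} proved local spectral determination for almost every
eccentricity. Both allow smooth competitors, and both use more of the
spectrum than (\ref{MM}).

Our first result settles the question of convergence.

\begin{introthm}\label{T1}
For any table the following are equivalent:
\begin{enumerate}
\item[(i)] there is a constant $C$ with $c_k\le C^k$ for all $k\ge1$;
\item[(ii)] the series $\sum c_kz^{2k}$ has positive radius of convergence;
\item[(iii)] near the circle of tangent rays, the billiard map is real
analytically conjugate to $(\theta,r)\mapsto(\theta+2\pi r,r)$ near $r=0$.
\end{enumerate}
When they hold, a collar of $\partial\Omega$ in $\Omega$ is foliated by
strictly convex caustics, and (\ref{MM}) is an equality for large $q$.
\end{introthm}

\noindent There is no absolute value in (i). For example, if a table has
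only finitely many longest $q$-gons for infinitely many $q$, then a
subsequence of the $c_k$ tends to $+\infty$ faster than any exponential.

The second result removes all restrictions on the eccentricity from local
spectral determination, in the analytic class. Write $p_\Omega$ for the
support function of $\Omega$.

\begin{introthm}\label{T2}
Let $\mathcal E$ be an ellipse with $p_{\mathcal E}$ holomorphic and bounded
on $|\im\psi|<h_0$. There is $\varepsilon>0$ with the following property.
If $p_\Omega$ is holomorphic on this strip with
$|p_\Omega-p_{\mathcal E}|<\varepsilon$, and if $\Omega$ has the same series
(\ref{MM}) as $\mathcal E$, then $\Omega$ is congruent to $\mathcal E$. The
same holds if $\Omega$ has the Dirichlet spectrum of $\mathcal E$.
\end{introthm}

Without a closeness assumption we obtain:

\begin{introcor}
A table with the Dirichlet spectrum of an ellipse $\mathcal E$ satisfies
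(iii), and so has a collar foliated by caustics. If ellipses are the only
tables satisfying (iii), then it is congruent to $\mathcal E$.
\end{introcor}

\noindent The hypothesis in the last sentence is a special case of the
Birkhoff conjecture near the boundary. We do not prove it, so the global
determination of ellipses remains conditional here. We recall that a proof
of that conjecture was announced by OpenAI in 2026. We have not checked it
and make no use of it.

The method is modelled on that of Cahen, Gutt, Horowitz and Rawnsley
\cite{CGHR} for symplectic connections on tori. They make a formal curve
translation invariant, order by order, by formal symplectomorphisms. At
second order they average over the torus, which kills the exact terms and
leaves a quadratic condition. We do the same with the angle of reflection
as formal parameter. Our quadratic term is a sum over resonances in which
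all residues have the same sign. A bound on one coefficient of (\ref{MM})
therefore bounds all the resonant terms together, and this makes the
recursion converge. Iteration on the order of vanishing is classical (see
\cite{LS} and its references). The sign argument is akin to Pringsheim's
theorem on series with positive coefficients. Vig \cite{Vig} used the
quadratic leading part of each single $c_k$ to prove compactness results.

In \S\ref{s:bill} we write the billiard as a periodic Hamiltonian system,
and in \S\ref{s:formal} we attach a formal series to such a system.
\S\ref{s:second} analyses the second order term. \S\ref{s:rec} contains the
recurrence lemma and the proof of Theorem \ref{T1}. Ellipses are treated in
\S\ref{s:ell}.

\section{Billiards and Twist Systems}\label{s:bill}

Let $\theta,t\in\T=\R/2\pi\Z$ and let $r$ be near $0$. We treat two cases
together:
\begin{itemize}
\item the \textit{boundary case}: $a=1$ and $\omega=0$;
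\item the \textit{interior case}: $a=0$ and
$|k\omega+l|\ge\gamma|k|^{-\tau}$ for all integers $k\ne0$ and $l$, where
$0<\gamma\le1$.
\end{itemize}
Only the first is needed for Theorem \ref{T1}. In that case we set
$\gamma=1$, $\tau=0$. Thus in both cases a non-zero $k\omega+l$ with
$k\neq0$ has modulus at least $\gamma|k|^{-\tau}$. Put
\[
T(\theta,r)=(\theta+2\pi(\omega+r),\,r).
\]
Let $J(r)$ be a real analytic germ with $J(0)=0$ and $J'=r^a/\Theta$, where
$\Theta$ is analytic and $\Theta(0)>0$. It defines
\[
\{F,G\}=\frac{F_\theta G_r-F_rG_\theta}{J'},\qquad
B_J=\int_0^r(\omega+r)\,dJ,\qquad b_J=\int_0^rJ\,dr .
\]

\begin{defn}
A \textbf{system} of order $m\ge2+2a$ is a pair $(J,R)$, where
$R(\theta,t,r)=O(r^m)$ is real and smooth. Its Hamiltonian is $H=B_J+R$,
and its \textbf{period map} is the flow of $\dot F=\{F,H\}$ from $t=0$ to
$t=2\pi$. The system is \textbf{analytic} if $R$ and all its
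$t$-derivatives are holomorphic and bounded on some domain
$\{|\im\theta|<h,\ |r|<\rho\}$.
\end{defn}

For $R=0$ the period map is $T$. For any period map $f$, the form
$f^*(Jd\theta)-Jd\theta$ is closed and vanishes along $r=0$. Let $A_f$ be
its primitive vanishing there; thus $A_T=2\pi b_J$. The \textit{mean
action} of a periodic orbit is the average of $A_f/2\pi$ over the orbit. An
area preserving change of coordinates that preserves the circle $r=0$
alters $A_f$ by a coboundary, and so preserves mean actions.

\begin{lem}\label{susp}
Let $f$ be real analytic near $r=0$ and preserve $d\theta\wedge dJ$. Assume
that $g=T^{-1}\circ f$ has the form $(\theta+O(r^{1+a}),\,r+O(r^{2+a}))$.
Then $f$ is the period map of an analytic system $(J,R)$ of order $2+2a$.
The construction is uniform for bounded families of maps, and $R$ is small
if $g$ is close to the identity.
\end{lem}

\begin{proof}
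Write $g(\theta,r)=(\theta_1,r_1)$ and use $(\theta,r_1)$ as coordinates.
The form
\[
(J(r)-J(r_1))\,d\theta+(\theta_1-\theta)\,dJ(r_1)
\]
is closed and vanishes at $r_1=0$. So it equals $dS$, with
$S=O(r_1^{2+2a})$ analytic. For $x\in[0,1]$ the equations
\[
J(r)=J(r_1)+xS_\theta,\qquad \theta_1=\theta+xS_{r_1}/J'(r_1)
\]
define analytic maps $g_x$ joining $\id$ to $g$. This path is generated by
the Hamiltonian $G_x(\theta_1,r_1)=S(\theta,r_1)$. Choose a smooth
$x:[0,2\pi]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $2\pi$, and set
\[
R(\theta,t,r)=\dot x(t)\,G_{x(t)}(\theta-t(\omega+r),r).
\]
The flow of $B_J+R$ is $g_{x(t)}$ followed by the time $t$ flow of $B_J$.
The last assertions are clear from the formulas.
\end{proof}

Let $s$ be arc length on $\partial\Omega$, let $\varrho(s)$ be the radius of
curvature, and let $\varphi$ be the angle between a ray and the tangent.
The billiard map $(s,\varphi)\mapsto(s',\varphi')$ extends analytically
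across $\varphi=0$, and \cite{Laz}
\begin{equation}\label{laz}
s'=s+2\varrho\varphi+O(\varphi^2),\qquad
\varphi'=\varphi-\tfrac23\varrho_s\varphi^2+O(\varphi^3).
\end{equation}
Scaling $\Omega$ multiplies $L$ and all the $c_k$ by one constant. So we may
assume that $\ell=\int\varrho^{-2/3}ds$ satisfies $\ell^3=8\pi$.

\begin{lem}\label{bill}
The billiard map is the period map of an analytic system of order $4$ in
the boundary case. A longest $q$-gon gives an orbit of period $q$ and
rotation number $1/q$. This orbit contains a point with $r=O(1/q)$, and its
mean action is $(L-L_q)/2\pi q$.
\end{lem}

\begin{proof}
Put $d\theta=(2\pi/\ell)\varrho^{-2/3}ds$,
$r=2\sin(\varphi/2)\sqrt{ds/d\theta}$ and $J=r^2/2$. Then
$Jd\theta=(1-\cos\varphi)\,ds$. If $d(s,s')$ is the length of the chord,
its differential is $\cos\varphi'\,ds'-\cos\varphi\,ds$. Hence the map
preserves $d\theta\wedge dJ$, and $A_f=s'-s-d(s,s')$. By (\ref{laz}) we have
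$\theta'=\theta+2\pi r+O(r^2)$ and $r'=r+O(r^3)$, so Lemma \ref{susp}
applies. Finally, some side of the $q$-gon cuts off an arc of length at
most $L/q$.
\end{proof}

\section{Formal curves}\label{s:formal}

The Taylor series of $R$ is a formal curve of functions on the torus $\T^2$
with coordinates $(\theta,t)$. It lies in $\A=C^\infty(\T^2)[\![r]\!]$. For
$F\in\A$ write
\[
F=\sum_{k,l}F_{kl}(r)e^{i(k\theta+lt)},\qquad F_{kl}=\sum_nF_{n,kl}\,r^n,
\qquad \av F=F_{00}.
\]
We want to make this curve $\T^2$-invariant, using two kinds of change of
coordinates. Both preserve mean actions.

\medskip\noindent\textbf{Type A.} Let $\chi=O(r^{2+a})$ be real and
polynomial in $r$. Use its time one map, with $t$ frozen. On Taylor series
this acts by $\exp L_\chi$, where $L_\chi F=\{F,\chi\}$. Adjoin a variable
$E$ conjugate to $t$, with $L_\chi E=-\chi_t$. Then $E+H$ becomes
$\exp(L_\chi)(E+H)$, and
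\[
L_\chi(E+B_J)=-D\chi,\qquad D=\partial_t+(\omega+r)\partial_\theta .
\]

\noindent\textbf{Type B.} Suppose $H=B_J+A(r)+R$, with $A$ analytic and
$A=O(r^m)$. Use $\tilde r=r+A'/J'$ as a new coordinate, and put
$\tilde J(\tilde r)=J(r)$. (If $a=0$ and $m=2$ we only do this for small
$A$.) Since $d(B_J+A)=(\omega+\tilde r)\,dJ$, the Hamiltonian becomes
$B_{\tilde J}+R$. The number $b_{\tilde J}(z)$ is the stationary value of
$r\mapsto(\omega+z)J-B_J-A$. Expanding at $r=z$ gives, for $m\ge4$,
\begin{equation}\label{leg}
b_{\tilde J}=b_J-A+\frac{(A')^2}{2J'}+O(r^{3m-6}).
\end{equation}

For $R$ of order $m$, the equation $D\chi=R-\av R$ has a unique solution
$\chi\in\A$ with $\av\chi=0$, namely
\begin{equation}\label{chi}
\chi_{kl}=\frac{R_{kl}(r)}{i(kr+k\omega+l)},\qquad (k,l)\ne(0,0).
\end{equation}
The denominator vanishes at $r=0$ only if $a=1$ and $l=0$. Hence
$\chi=O(r^{m-a})$, and $L_\chi$ raises orders by at least $m-1-2a$.

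\begin{lem}\label{finite}
Finitely many changes bring a system to any prescribed order. An analytic
system remains analytic, with an arbitrarily small loss in $h$, if $\rho$
is decreased; this is uniform for bounded families. If $a=0$ and $R$ is
small enough, the loss in $\rho$ is also arbitrarily small, and the new $R$
and the change in $J$ are small.
\end{lem}

\begin{proof}
Apply the change of type A given by the Taylor polynomial of degree $m$ of
(\ref{chi}). The Hamiltonian becomes $B_J+R_{m,00}r^m+O(r^{m+1})$, and a
change of type B absorbs the monomial. The coefficients of $\chi$ are
obtained from those of $R$ by Fourier multipliers bounded by a power of
$1+|k|$. This gives the statements on analytic systems.
\end{proof}

A \textit{test sequence} is a sequence of periodic orbits with periods
$q\to\infty$ and rotation numbers $\omega+z$, such that, for some constant
$c>0$, we have $q^{-c}\le|z|\le c/q$ and each orbit contains a point with
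$|r|\le c/q$.

\begin{lem}\label{inv}
Suppose a system has a test sequence. There is a unique formal series
$b(z)=\sum b_nz^n$ to which the mean actions of test sequences are
asymptotic. It is unchanged by changes of type A and B. For a system of
order $m\ge4$ we have $b=b_J+O(z^m)$.
\end{lem}

\begin{proof}
By (\ref{leg}), the step of order $m\ge4$ in Lemma \ref{finite} alters $b_J$
by $O(r^m)$. Let $b$ be the formal limit. For a system of order $M$,
\[
f=T+\bigl(O(r^{M-2}),O(r^{M-1})\bigr),\qquad A_f=2\pi b_J(r)+O(r^{M-2}).
\]
Along a test orbit $r$ therefore varies by $O(q^{2-M})$. Computing the
rotation number gives $r=z+O(q^{2-M})$. So the mean action is
$b_J(z)+O(q^{2-M})$, and $M$ is arbitrary. Since $|z|\ge q^{-c}$, these
asymptotics determine $b$. Invariance follows from that of mean actions.
\end{proof}

All systems considered from now on have a test sequence. For the billiard,
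Lemma \ref{bill} provides one, and
\begin{equation}\label{bc}
b(z)=-\frac1{2\pi}\sum_{k\ge1}c_k\,z^{2k+1}.
\end{equation}

\section{The Second Order Term}\label{s:second}

\begin{lem}\label{second}
Let $(J,R)$ have order $m\ge6$ and let $\chi$ be given by (\ref{chi}). Put
$\psi=r\chi_\theta$ and $P=\av{R\psi}$. Then
\begin{equation}\label{ident}
2r^{2+a}\bigl(b-b_J+\av R\bigr)-\Theta\,\bigl(r\av R'\bigr)^2
=\Theta\,(rP'-P)+O(r^{3m-4}).
\end{equation}
\end{lem}

\begin{proof}
We may replace formal series by Taylor polynomials of high degree, so that
they define actual changes of coordinates. As $L_\chi$ raises orders by at
least $m-3$,
\[
\exp(L_\chi)(E+B_J+R)=E+B_J+\av R+\tfrac12\{R+\av R,\chi\}+O(r^{3m-6}).
\]
The bracket is $O(r^{2m-3})$. A second change of type A, with generator
$O(r^{2m-4})$, replaces it by its average and creates only terms
$O(r^{3m-6})$.

Now $\{\av R,\chi\}$ is a $\theta$-derivative, so its average is zero.
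Integration by parts in $\theta$ gives
\[
J'\av{\{R,\chi\}}=\av{R_\theta\chi_r-R_r\chi_\theta}
=-\av{R\chi_\theta}'=-(P/r)'.
\]
The Hamiltonian is thus $B_J+A+O(r^{3m-6})$, with $A=\av R-(P/r)'/2J'$. By
(\ref{leg}) and Lemma \ref{inv},
\[
b=b_J-\av R+\frac{(\av R')^2}{2J'}+\frac{(P/r)'}{2J'}+O(r^{3m-6}).
\]
Multiply by $2r^{2+a}$.
\end{proof}

We use the submultiplicative norms
\[
\|F\|_{h,\rho}=\sum_{n,k,l}|F_{n,kl}|\,e^{h|k|}\rho^n,
\]
and write $\|F\|_\rho$ for a series in $r$ alone. We denote by $[F]_n$ the
coefficient of $r^n$.

\begin{lem}\label{pole}
Let $\|F\|_\rho<\infty$ and $r_0\ne0$. Put $F^*=F(r_0)$ if $|r_0|<\rho$,
and $F^*=0$ otherwise. Then, for every $n$,
\[
\Bigl|\Bigl[\frac{r}{r-r_0}F\Bigr]_n+F^*r_0^{-n}\Bigr|
\le\rho^{-n}\|F\|_\rho .
\]
\end{lem}

\begin{proof}
The coefficient is $-\sum_{j<n}[F]_jr_0^{j-n}$, which gives the result for
$|r_0|\ge\rho$. For $|r_0|<\rho$ it equals
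$-F(r_0)r_0^{-n}+\sum_{j\ge n}[F]_jr_0^{j-n}$.
\end{proof}

Set $h_m=e^{-\sqrt m}$ and $m'=\lceil4m/3\rceil$. For $0<\rho\le1$ we say
that a system satisfies $\mathcal H(m,\rho)$ if it has order $m$ and
\begin{gather*}
\|R\|_{h_m,\rho}\le\rho^{2+a},\qquad \|\Theta-1\|_\rho\le\tfrac14,\\
b_n\ge-\rho^{2+a-n}\quad\text{for all $n\ge m$ with $n\equiv a\bmod2$.}
\end{gather*}
In this section and the next, constants $C$ depend only on $\gamma$ and
$\tau$ unless they occur in condition (i).

\begin{lem}\label{pos}
Assume $\mathcal H(m,\rho)$ with $m\ge20$. For $n<m'$ the series
(\ref{chi}) satisfies
\begin{align}
\rho^n\sum_l|\chi_{n,kl}|&\le C\sqrt m\,\rho^{1+a}
&&\text{for all }k,\label{low}\\
\rho^n\sum_l|\chi_{n,kl}|&\le
2\rho^{1+a}(C|k|)^{(\tau+1)m'}e^{-h_m|k|}
&&\text{for }k\ne0.\label{high}
\end{align}
\end{lem}

\begin{proof}
Put $\sigma=\rho^{2+a}$. Since $R$ is real, $R_{-k,-l}$ is the series
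$\bar R_{kl}$ with conjugate coefficients. Hence
\[
\psi_{kl}=g_{kl}R_{kl},\qquad P=\sum_{k\neq0,\,l}g_{kl}R_{kl}\bar R_{kl},
\qquad g_{kl}=\frac{r}{r-r_{kl}},
\]
for $k\ne0$, where $r_{kl}=-\omega-l/k$ is \emph{real}. If $r_{kl}=0$ then
$g_{kl}=1$. Define
\[
\lambda_{kl}=|R_{kl}(r_{kl})|\,(\rho/|r_{kl}|)^{m'}
\quad\text{if }0<|r_{kl}|<\rho,
\]
and $\lambda_{kl}=0$ otherwise. Since $|r_{kl}|\ge\gamma|k|^{-\tau-1}$ when
$r_{kl}\neq0$,
\begin{equation}\label{apriori}
\sum_l\lambda_{kl}\le(|k|^{\tau+1}/\gamma)^{m'}\sum_l\|R_{kl}\|_\rho
\le(|k|^{\tau+1}/\gamma)^{m'}\sigma e^{-h_m|k|}.
\end{equation}
In particular $Z=\sum\lambda_{kl}^2$ is finite.

Apply Lemma \ref{pole} to $R_{kl}\bar R_{kl}$, whose value at $r_{kl}$ is
$|R_{kl}(r_{kl})|^2\ge0$, and sum over $k$ and $l$. In the even degree $2m'$
all the polar contributions have the same sign. Since
$\sum\|R_{kl}\|_\rho^2\le\sigma^2$, we get
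\[
\rho^{2m'}[P]_{2m'}\le-Z+\sigma^2,\qquad
\rho^n|[P]_n|\le Z+\sigma^2\quad(n\le2m').
\]
We now compare the coefficients of $r^{2m'}$ in (\ref{ident}), multiplied by
$\rho^{2m'}$. This is allowed because $2m'<3m-4$. As
$\|\Theta-1\|_\rho\le1/4$, the right side is at most
\[
(2m'-1)\bigl(-Z+\sigma^2+\tfrac14(Z+\sigma^2)\bigr).
\]
On the left, the term containing $b$ is
$2\rho^{2m'}b_{2m'-2-a}\ge-2\sigma^2$. The other terms are at most
$Cm^2\sigma^2$ in modulus, since $\|b_J\|_\rho\le\sigma$ and
$\|\av R\|_\rho\le\sigma$. Therefore
\[
Z\le Cm\,\sigma^2 .
\]

For $k\ne0$ we have $\chi_{n,kl}=\psi_{n+1,kl}/ik$. Lemma \ref{pole},
applied to $R_{kl}$, gives for $n<m'$
\[
\rho^{n+1}|k|\,|\chi_{n,kl}|\le\lambda_{kl}+\|R_{kl}\|_\rho .
\]
For fixed $k$, at most $2|k|$ of the $\lambda_{kl}$ are non-zero, and each
is at most $\sqrt Z$. This proves (\ref{low}) for $k\ne0$, and
(\ref{apriori}) proves (\ref{high}). For $k=0$, use $\chi_{0l}=R_{0l}/il$.
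\end{proof}

\section{A Recurrence Lemma}\label{section:recurrence}\label{s:rec}

The bound (\ref{low}) has no decay in $k$, so the strip of analyticity in
$\theta$ shrinks to zero during the recursion. The radius in $r$ does not,
and this will allow us to recover the strip at the end.

\begin{lem}\label{rec}
There is $m_0=m_0(\gamma,\tau)$ with the following property. Assume
$\mathcal H(m,\rho)$ with $m\ge m_0$, and put
\[
\eta=e^{-m^{2/3}/2},\qquad\rho'=\rho\,e^{-2m^{-1/3}} .
\]
A change of type A followed by one of type B gives a system
$(\tilde J,\tilde R)$ of order $m'$ with
\[
\|\tilde R\|_{h_{m'},\rho'}\le(\rho')^{2+a},\qquad
\|\tilde\Theta-1\|_{\rho'}\le\|\Theta-1\|_\rho+\eta .
\]
The corresponding substitution $\mathcal U$ satisfies
\begin{gather*}
\|\mathcal UF\|_{h_{m'},\rho'}\le(1+\eta)\|F\|_{h_m,\rho},\\
\|\mathcal U\theta-\theta\|_{h_{m'},\rho'}\le\eta,\qquad
\|\mathcal Ur-r\|_{h_{m'},\rho'}\le\eta\rho,
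\end{gather*}
and the last two series are $O(r^{m-3})$.
\end{lem}

\begin{proof}
We take $m$ large throughout. The letter $\mu$ stands for any quantity of
the form $\exp(-m^{2/3}+C\sqrt m)$; thus $\mu\le\eta$. Let $\Lambda$ be the
operator multiplying $F_{n,kl}$ by $n+|k|$. The definitions give
\begin{equation}\label{cauchy}
\begin{gathered}
\|\{F,G\}\|_{h,x}\le Cx^{-1-a}\|\Lambda F\|_{h,x}\|\Lambda G\|_{h,x}
\qquad(x\le\rho,\ G=O(r^2)),\\
\|\Lambda F\|_{h-y,\,xe^{-y}}\le(ey)^{-1}\|F\|_{h,x}.
\end{gathered}
\end{equation}

\textit{The generator.} Let $\hat\chi$ be the part of (\ref{chi}) of degree
less than $m'$. Put $\delta=h_{m'}$ and $Q=m^2/h_m$. Then $2\delta Q\le1$
and $2\delta\le h_m/4$. Also
\[
(C|k|)^{(\tau+1)m'}\le e^{h_m|k|/2}\qquad\text{for }|k|\ge Q .
\]
Indeed, at $|k|=Q$ the two logarithms are $O(m^{3/2})$ and $m^2/2$, and
their difference increases beyond $Q$. Using (\ref{low}) for $|k|<Q$ and
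(\ref{high}) for $|k|\ge Q$, we get
\[
\|\Lambda\hat\chi\|_{2\delta,\rho}\le e^{3\sqrt m}\rho^{1+a}.
\]
Put $\rho_1=\rho e^{-m^{-1/3}}$ and $\rho_2=\rho_1e^{-\delta}$. Since
$\hat\chi$ and $R$ are $O(r^{m-1})$,
\begin{equation}\label{small}
\|\Lambda\hat\chi\|_{2\delta,\rho_1}\le\mu\rho^{1+a},\qquad
\|R\|_{2\delta,\rho_1}\le\mu\rho^{2+a}.
\end{equation}
Apply (\ref{cauchy}) $p$ times with $y=\delta/p$, and use $(p/e)^p\le p!$.
This gives
\begin{equation}\label{lie}
\|L_{\hat\chi}^pF\|_{\delta,\rho_2}\le p!\,\mu^p\,\|F\|_{2\delta,\rho_1}.
\end{equation}

\textit{The change of type A.} The series $D\hat\chi$ is the part of
$R-\av R$ of degree less than $m'$, plus the single term
$r^{m'}\partial_\theta[\chi]_{m'-1}$. So
$\|D\hat\chi\|_{2\delta,\rho_1}\le\mu\rho^{2+a}$ by (\ref{small}). The new
Hamiltonian is $B_J+\av R+R_1$, where
\[
R_1=\bigl(R-\av R-D\hat\chi\bigr)+\sum_{p\ge1}\frac{L_{\hat\chi}^pR}{p!}
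-\sum_{p\ge2}\frac{L_{\hat\chi}^{p-1}D\hat\chi}{p!}.
\]
The first term is $O(r^{m'})$ and the others are $O(r^{2m-3})$. By
(\ref{lie}), $\|R_1\|_{\delta,\rho_2}\le\mu\rho^{2+a}$.

\textit{The change of type B.} We absorb $\av R$. The series
$\av R'/J'=O(r^{m-2})$ has norm at most $\mu\rho$ at radius $\rho_2$. Let
$\phi$ be the inverse of $r\mapsto r+\av R'/J'$. Since
$\rho_2-\rho'\ge\rho/(2m^{1/3})$, the inverse function theorem and Cauchy's
estimates give
\[
\|\phi/r-1\|_{\rho'}+\|\phi'-1\|_{\rho'}\le\mu .
\]
Thus $\|\phi\|_{\rho'}\le\rho_2$, and hence
$\|F\circ\phi\|_{\delta,\rho'}\le\|F\|_{\delta,\rho_2}$ for every $F$. The
bounds on
\[
\tilde R=R_1\circ\phi,\qquad
\tilde\Theta=(\Theta\circ\phi)\,(r/\phi)^a/\phi'
\]
follow. So do those on $\mathcal UF=(\exp(L_{\hat\chi})F)\circ\phi$, by
(\ref{small}) and (\ref{lie}), because $L_{\hat\chi}\theta=\hat\chi_r/J'$
and $L_{\hat\chi}r=-\hat\chi_\theta/J'$.
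\end{proof}

\begin{prop}\label{conv}
Enlarge $m_0$ if necessary, and assume $\mathcal H(m,\rho)$ with $m\ge m_0$
and $\|\Theta-1\|_\rho\le1/8$. Assume that the period map $f$ is holomorphic
on $\{|\im\theta|<h_m,\ |r|<\rho\}$, with $|f-T|\le1$ there. Then there is a
real analytic map $\Phi=\id+O(r^2)$ with
\[
f\circ\Phi=\Phi\circ T .
\]
It is a holomorphic embedding of a complex neighbourhood of
$\T\times\{0\}$. This neighbourhood, and the bounds for $\Phi$ and
$\Phi^{-1}$, depend only on $\rho$.
\end{prop}

\begin{proof}
Iterate Lemma \ref{rec}. The orders $m_j$ grow geometrically. For $m_0$
large, the radii therefore stay above $\rho/2$ and
$\sum\eta_j<\min(1/8,h_m/4)$. The condition on $b$ persists, since $b$ is
invariant and the radii decrease. So $\mathcal H$ holds at every step.

The composites of the changes converge formally to a map
$(\theta+v,r+w)$ with
\[
v,w=O(r^2),\qquad\|v\|_{0,\rho/2}<h_m,\qquad\|w\|_{0,\rho/2}<\rho/2 .
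\]
Let $\Phi=\id+u$ be its restriction to $t=0$. For each real $\theta$ it is
holomorphic in $|r|<\rho/2$ and takes values in the domain of $f$. A system
of order $m_j$ has period map $T+O(r^{m_j-2})$. Hence
$f\circ\Phi=\Phi\circ T$ as formal series in $r$, that is,
$u\circ T=f\circ\Phi-T$.

Take Fourier coefficients in $\theta$:
\[
e^{2\pi ik(\omega+r)}u_k(r)=(f\circ\Phi-T)_k(r).
\]
Both sides are convergent series, so this is an identity of functions on
$|r|\le\rho/2$. There $u_k$ and the right side are bounded by an absolute
constant $C_0$. On one third of the circle $|r|=\rho/2$ we have
$-k\im r\ge|k|\rho/4$, and so $|u_k|\le C_0e^{-\pi|k|\rho/2}$. Seen from any
point of $|r|\le\rho/4$, this arc has harmonic measure at least $1/9$. The
two constants theorem gives
\[
|u_k(r)|\le C_0e^{-\pi|k|\rho/18}\qquad(|r|\le\rho/4).
\]
Thus $u$ is holomorphic on $\{|\im\theta|<\rho/8,\ |r|<\rho/4\}$, with a
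bound depending only on $\rho$. Since $u=O(r^2)$, the remaining assertions
follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Clearly (ii) implies (i).

Assume (i). By Lemmas \ref{bill} and \ref{finite}, the billiard map is
analytically conjugate to the period map of an analytic system of order
$m\ge m_0$, with $\Theta(0)=1$. The loss in the strip is arbitrarily small,
so we can choose $m$ with $h_m$ less than half of the final width. Now let
$\rho\to0$. We have $\|R\|_{h_m,\rho}=O(\rho^m)$ and
$\|\Theta-1\|_\rho=O(\rho)$. By (\ref{bc}), the condition on $b$ reads
$c_k\le2\pi\rho^{2-2k}$ for $2k+1\ge m$, and this follows from (i) when
$\rho$ is small. Proposition \ref{conv} gives (iii).

Assume (iii). In the new coordinates the area form is $T$-invariant. Its
density is constant on each circle with $r$ irrational, hence independent
of $\theta$. So the form is $d\theta\wedge dJ(r)$ with $J$ analytic. For
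large $q$ a longest $q$-gon meets the coordinate neighbourhood, and so lies
on the circle $r=1/q$. Therefore $L-L_q=2\pi q\,b_J(1/q)$. This proves (ii)
and the equality in (\ref{MM}).

Finally, the invariant circle with parameter $r>0$ consists of lines with
support function
\[
p_\Omega(\psi)-\alpha(\psi)r^2+O(r^3),\qquad\alpha>0,
\]
where the remainder is analytic in $(\psi,r)$. Indeed, a chord of angle
$\varphi$ has sagitta $\varrho\varphi^2/2+O(\varphi^3)$. For small $r$ these
are the support functions of nested strictly convex curves, which foliate a
collar.
\end{proof}

\section{Tables with the invariants of an ellipse}\label{s:ell}

We use the following known results.

\medskip\noindent\textbf{(a)} \cite{Sib} Mather's function $\beta$, the
minimal mean action at a given rotation number, is convex. It equals the
mean action on every rotational invariant curve. There is at most one such
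curve for each irrational rotation number.

\medskip\noindent\textbf{(b)} \cite{KS} The billiard in an ellipse has
analytic action-angle coordinates, with non-zero twist, for rotation
numbers in $(0,1/2)$.

\medskip\noindent\textbf{(c)} The analytic twist theorem \cite{SM}. Let
exact area preserving real analytic maps converge to an integrable map with
non-zero twist, uniformly on a complex neighbourhood of an invariant circle
with Diophantine rotation number $\omega$. Then they eventually have
analytic invariant circles on which they are conjugate to that rotation.
The parametrisations converge to the unperturbed one on a fixed strip.

\medskip\noindent\textbf{(d)} The theorem of Kaloshin and Sorrentino
\cite{KS}. For each ellipse and each $K>0$ there is $\varepsilon>0$ such
that the following holds. A convex domain that is $K$-close to the ellipse
in $C^{39}$ and $\varepsilon$-close in $C^1$, and has for every $q\ge3$ a
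caustic of rotation number $1/q$ whose tangent orbits are all periodic, is
an ellipse.

\medskip\noindent\textbf{(e)} \cite{MM} Consider smooth domains of positive
curvature in which $L$ is not a limit from below of lengths of closed
orbits winding more than once. Two such domains with the same Dirichlet
spectrum have the same series (\ref{MM}).

\medskip
Every table satisfies the hypothesis of (e). A closed orbit of length less
than $L$ with many reflections has a short chord. Since $r'=r+O(r^3)$, it
then stays close to the boundary, and so winds once. The remaining orbits of
length less than $L$ have boundedly many reflections. Their lengths are
critical values of finitely many analytic functions on compact critical
sets, so there are finitely many of them.

An ellipse satisfies (iii). Joachimsthal's integral has the form
$F=u(s)\sin\varphi$ with $u>0$ analytic, and the area form is
$F\,w(s,F)\,ds\wedge dF$ with $w>0$ analytic. Integrating $w\,ds$ along the
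levels of $F$ gives the angle $\theta$, and the rotation number gives $r$.

\begin{lem}\label{twoell}
Two ellipses with the same series (\ref{MM}) are congruent.
\end{lem}

\begin{proof}
Their $\beta$-functions are analytic on $[0,1/2)$ and have the same Taylor
series at $0$. By continuity they agree at $1/2$. So the ellipses have the
same perimeter and the same diameter.
\end{proof}

The Corollary now follows from (e), Theorem \ref{T1} and Lemma
\ref{twoell}. For Theorem \ref{T2}, we extend the collar until (d) applies.

\begin{prop}\label{extend}
Let $\Omega_j$ be tables with the same series (\ref{MM}) as an ellipse
$\mathcal E$, such that $p_{\Omega_j}\to p_{\mathcal E}$ uniformly on a
strip. Then each $x\in[0,1/2)$ has the following property. For rotation
numbers $r$ in some neighbourhood of $x$, and for all large $j$, the
billiard map $f_j$ of $\Omega_j$ is analytically conjugate to
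$(\theta,r)\mapsto(\theta+2\pi r,r)$, with complex domains and bounds
independent of $j$.
\end{prop}

\begin{proof}
In the coordinates of Lemma \ref{bill}, the maps $f_j$ converge to the map
$f_{\mathcal E}$ of the ellipse. The convergence holds on a complex
neighbourhood of the circle $r=0$, and on one of each invariant curve of
$f_{\mathcal E}$ with rotation number in $(0,1/2)$. The constant in (i) is
the same for all $j$. Hence the proof of Theorem \ref{T1} works with the
same $m$ and $\rho$ for all large $j$, and $x=0$ has the property.

The property is open. Suppose it first fails at $x^*\in(0,1/2)$. Fix
$x<x^*$. For large $j$ the function $\beta_j$ is analytic on $[0,x]$, and it
has the Taylor series of $\beta_{\mathcal E}$ at $0$. Hence
\begin{equation}\label{beta}
\beta_j=\beta_{\mathcal E}\quad\text{on }[0,x].
\end{equation}

Use the angle and the rotation number of $\mathcal E$ as coordinates near
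its curve of rotation number $x^*$. Then $f_j\to f_{\mathcal E}$ on a complex
neighbourhood of some width $h^*$ in $\theta$. Choose $\rho$ small compared
with this neighbourhood and with $h^*$, and so small that the following hold
at each centre $\omega$ with $|\omega-x^*|<\rho$:
\begin{itemize}
\item the function $\Theta$ of the ellipse satisfies
$\|\Theta-1\|_{2\rho}\le1/16$, once the area form is scaled to make
$\Theta(0)=1$;
\item the Taylor coefficients of $\beta_{\mathcal E}$ at $\omega$ are
$O((2\rho)^{-n})$.
\end{itemize}
Let $\rho_*\le\rho$ be such that the neighbourhood in Proposition \ref{conv}
contains $\T\times[-\rho_*,\rho_*]$. It depends only on $\rho$. Now choose a
Diophantine $\omega\in(x^*-\rho_*/2,\,x^*)$, and then a large
$m\ge m_0(\gamma,\tau)$.

By (c), for large $j$ the map $f_j$ has an invariant circle of rotation
number $\omega$. An area preserving change of coordinates, tending to the
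identity as $j\to\infty$, moves this circle to $r=0$ and makes $f_j$ a
rotation on it. Lemmas \ref{susp} and \ref{finite}, in the interior case,
then give analytic systems $(J_j,R_j)$ of order $m$. They satisfy
$R_j\to0$ and $J_j\to J_{\mathcal E}$ on
$\{|\im\theta|<2h_m,\ |r|<3\rho/2\}$, and their period maps tend to $T$ there.

Since $\omega<x^*$, a neighbourhood of the circle is foliated by an analytic
family of invariant curves, and by (a) the circle is one of the leaves. On
the leaf with rotation number $\omega+z$ we therefore have $r=O(z)$. The
leaves whose rotation numbers are the convergents of $\omega$ provide a test
sequence. Our changes of coordinates alter the primitive of the area form by
a closed form, and $A_f$ by a constant and a coboundary. This alters mean
actions by an affine function of $z$. So by (\ref{beta}), $b$ is the Taylor
series of $\beta_{\mathcal E}(\omega+z)$, up to affine terms and the fixed
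scaling factor. As $m$ is large, $|b_n|\le\rho^{2-n}$ for $n\ge m$.

Proposition \ref{conv} therefore applies for all large $j$. It gives uniform
conjugacies for rotation numbers in $(\omega-\rho_*,\omega+\rho_*)$. This
interval contains $x^*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By (e) it suffices to treat the series. If the theorem fails, there are
tables $\Omega_j$ as in Proposition \ref{extend}, none congruent to
$\mathcal E$. By compactness of $[0,1/3]$, for large $j$ the map $f_j$ has an
invariant curve of periodic points with rotation number $1/q$ for every
$q\ge3$.

The envelopes of these curves are strictly convex caustics. For $q$ larger
than some $q_0$ independent of $j$, this follows from the end of the proof of
Theorem \ref{T1}. For each of the finitely many other $q$, the uniform bounds
show that the curves converge, with all derivatives, to the corresponding
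curve of $\mathcal E$, whose envelope is a confocal ellipse.

By (d), $\Omega_j$ is an ellipse for large $j$. By Lemma \ref{twoell} it is
congruent to $\mathcal E$, a contradiction.
\end{proof}

\end{document}
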